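\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\OPT}{{\sf OPT}}
\newcommand{\LP}{{\sf LP}}
\newcommand{\QF}{{\sf QF}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Neck}{\mathcal{N}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Optimal Search Trees are Within $\log\log\log n$ of a Linear Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An optimal dynamic binary search tree is a shortest walk on the associahedron through a prescribed list of faces. We use hyperbolic volume to prove that its cost agrees with the value of an explicit linear program up to a factor $O(\log\log\log n)$. The optimal cost can therefore be estimated to within this factor in polynomial time, improving on the factor $O(\log\log n)$ given by Tango trees.
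\end{abstract}

\maketitle

\section{Introduction}

The vertices of the associahedron are the binary search trees on $n$ keys, and its edges are rotations. D.~Sleator, R.~Tarjan, and W.~Thurston bounded distances in this graph from below using hyperbolic volume, and showed that a geodesic never leaves a face containing its endpoints~\cite{STT}. Following work of C.~Ceballos and V.~Pilaud~\cite{CP}, N.~Williams proved this ``in-your-face'' property for all $W$-associahedra~\cite{Williams}.

The theory of search trees asks about walks that must visit many faces in turn. The trees with a given key at the root form a face. For a sequence $X$ of keys, a shortest walk through the corresponding faces is an optimal way to serve $X$, and we write $\OPT(X)$ for its cost. This is the quantity that splay trees are conjectured to match~\cite{ST}. Even with all of $X$ known in advance, it is a long-standing problem to approximate it efficiently. (Exact distances between two vertices are NP-hard to compute, by a recent theorem of J.~Dorfer~\cite{Dorfer}.)

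To our knowledge, the best ratio achieved in polynomial time, even for estimating the number $\OPT(X)$, has been the $O(\log\log n)$ of the Tango trees introduced in 2004 by E.~Demaine, D.~Harmon, J.~Iacono, and M.~P\u{a}tra\c{s}cu~\cite{Tango}. Their analysis uses the first lower bound of R.~Wilber~\cite{Wilber}, which cannot give an essentially better ratio~\cite{CCS,LW}. Other lower bounds are available~\cite{Wilber,DHIKP}, but no better guarantee has been proved for them. The smaller ratios of P.~Chalermsook, J.~Chuzhoy, and T.~Saranurak require superpolynomial time~\cite{CCS}.

In this paper, we define a linear program $\LP(X)$ of polynomial size and prove that
\[\tfrac18\,\LP(X)\ \le\ \OPT(X)\ \le\ O(\log\log\log n)\cdot\LP(X).\]
We set up the program in Section~\ref{sec:fill}. In Section~\ref{sec:motion}, we replace walks by continuous motions of points on a line, and show that a search tree can follow any motion with overhead $O(\log\log\log n)$ (Theorem~\ref{thm:follow}). In Section~\ref{sec:volume}, we turn a solution of the program into a motion, losing only a constant factor (Theorem~\ref{thm:motion}), and conclude the main theorem (Theorem~\ref{thm:main}). The new idea is to use volume for an \emph{upper} bound. We encode the unserved requests in a hyperbolic $3$-manifold, and we serve them by deforming its boundary so that its volume drops at a definite rate.

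\section{Walks and Fillings}
\label{sec:fill}

A \defn{tree} is a plane binary tree with leaves $0,1,\ldots,n$. The \defn{key} $k\in\{1,\ldots,n\}$ is the internal node separating the leaves $k-1$ and $k$. We fix a sequence of keys $X=(k_1,\ldots,k_m)$.

\begin{definition}[\cite{Wilber}]
$\OPT(X)$ is the minimum of $m+\sum_{t<m}d(T_t,T_{t+1})$, where $d$ is the rotation distance and $T_t$ ranges over the trees with root $k_t$.
\end{definition}

Up to a constant factor, this is the optimal offline cost in the other usual models of search trees~\cite{Wilber,Harmon,DHIKP}. Prescribing the initial tree adds $O(n)$.

We relax trees to real simplicial $2$-chains. For the distance between two trees, relaxations of this kind go back to~\cite{STT,MT}. We write $[i,j,k]$ for an oriented triangle, taken to be zero if a vertex is repeated, and $\|\zeta\|$ for the $\ell^1$-norm of a chain $\zeta$. A \defn{filling} of a list of vertices $(i,i+1,\ldots,j)$ is a $2$-chain on these vertices with boundary $[i,i+1]+\cdots+[j-1,j]-[i,j]$. Let $Q(i,j,k,l):=[i,j,k]+[i,k,l]$.

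\begin{definition}
$\LP(X)$ is the minimum of $m+\sum_{t<m}\|\zeta_t-\zeta_{t+1}\|$ over all chains
\[\zeta_t=Q(0,k_t-1,k_t,n)+\zeta_t'+\zeta_t'',\]
where $\zeta_t'$ fills $(0,\ldots,k_t-1)$ and $\zeta_t''$ fills $(k_t,\ldots,n)$.
\end{definition}

This is a linear program with $O(mn^3)$ variables and constraints.

\begin{lemma}
\label{lem:easy}
$\LP(X)\le 8\,\OPT(X)$.
\end{lemma}

\begin{proof}
To a tree we associate the sum of the chains $Q(i,k-1,k,j)$ over its keys $k$, where $i,\ldots,j$ are the leaves below $k$. By induction, each subtree gives a filling of its leaves. A rotation replaces two of these quadrilaterals.
\end{proof}

The opposite comparison is trivial for bounded $n$, so we assume from now on that $n$ is large. We put $N:=n+4$ and $\Lambda:=\log\log N$. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line, and $\asymp$ means equality up to such constants.

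\section{Motions}
\label{sec:motion}

A \defn{configuration} is a list of real numbers $p_{-1}<p_0<\cdots<p_{n+1}$, which we call \defn{marks}. The marks $p_0,\ldots,p_n$ stand for the leaves, and the other two are auxiliary. A configuration \defn{serves} the key $k$ if
\[p_k-p_{k-1}\ge 0.9\,(p_{n+1}-p_{-1}).\]

\begin{definition}
Let $z$ be a complex number with imaginary part $y>0$, and let $u$ be a complex number with $|u|=1$. The corresponding \defn{elementary field} on $\mathbb{R}$ is
\[v(x)=\Re\frac{u\,y^2}{z-x}.\]
A \defn{motion} of \defn{duration} $S$ moves the line along finitely many elementary fields, one after the other, for total time $S$. Started at a given configuration, it \defn{serves} $X$ if it passes through configurations serving $k_1,\ldots,k_m$ in this order.
\end{definition}

These notions are invariant under increasing affine maps. In this section, we prove the following.

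\begin{theorem}
\label{thm:follow}
If a motion of duration $S$ serves $X$, then $\OPT(X)\le m+CS\log\Lambda$.
\end{theorem}

\subsection{A Balanced Tree}
\label{sec:balanced}

We maintain an infinite binary tree of intervals with root $[p_{-1},p_{n+1}]$. A \defn{node} is a triple of points $a<b<a'$ carried by the motion; its interval $[a,a']$ is split at $b$ into the intervals of its children. We write
\[r:=a'-a\qquad\text{and}\qquad\lambda:=\log\frac{a'-b}{b-a}.\]
Initially all nodes have $|\lambda|<1$, and no split point is a mark. We keep each child between $\frac15$ and $\frac45$ of the length of its parent, using the rule for weight-balanced trees~\cite{NR,BM}.

Suppose that the left child of a node reaches the fraction $\frac15$ (the other case is symmetric). Let $f$ be the fraction of the right child taken by its left child, and let $g$ be the fraction of this grandchild taken by its own left child.
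\begin{itemize}
\item If $f\le\frac35$, we perform a single rotation. The two new nodes are split in the fractions $\frac{1}{1+4f}$ and $\frac{1+4f}{5}$.
\item If $f>\frac35$, we perform a double rotation. The three new nodes are split in the fractions $\frac1{1+4fg}$, $\frac{1-f}{1-fg}$, and $\frac{1+4fg}5$.
\end{itemize}
All these fractions lie in $[0.23,0.77]$. So a node triggers a rotation only after its $\lambda$ has changed by more than $0.17$, and it is then destroyed. Since the motion is piecewise smooth, very short nodes never trigger and the others need a definite time to do so. There are therefore finitely many rotations.

Restricting to the marks $p_0,\ldots,p_n$ gives a walk on the associahedron. When the configuration serves $k$, the root is split between $p_{k-1}$ and $p_k$, so the restricted tree has root $k$. Call a node \defn{occupied} if its interval contains a mark. Only rotations triggered by occupied nodes can change the restricted tree, so it suffices to bound the number of occupied nodes whose $\lambda$ changes by $0.17$.

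While the field with parameter $z$ is acting, we associate to each node the numbers
\[R:=r+|z-b|,\qquad U:=\frac{ry}{R^2},\qquad \chi:=\frac rR .\]
For a point $q$ carried by the motion, with $|q-b|\ge3r$, define
\[\theta(q):=\lambda+\log\frac{q-a}{q-a'}.\]
The \defn{offset} $\theta(q)-\lambda$ has the sign of $q-b$, and $|\theta(q)-\lambda|\asymp r/|q-b|$.

\begin{lemma}
\label{lem:rates}
$|\dot\lambda|\le CU$, and $|\dot\theta(q)|\le C_1U\min\big(1,\chi/|\theta(q)-\lambda|\big)$ for an absolute constant $C_1$.
\end{lemma}

\begin{proof}
The divided differences of $v$ are $v[x_0,\ldots,x_k]=\Re\big(uy^2/\prod_j(z-x_j)\big)$, and
\[\dot\lambda=r\,v[a,b,a'],\qquad \dot\theta(q)=r\,(b-q)\,v[a,b,a',q].\]
If $|z-b|<2r$, then two of the points $a,b,a'$ are at distance at least $r/10$ from $z$, and $|b-q|\le3|z-q|$. Both derivatives are then at most $Cy/r\le CU$, while $\chi\ge\frac13$. If $|z-b|\ge 2r$, then all three distances are $\asymp R$. We conclude by noting that $|b-q|/|z-q|$ is at most $1+R/y$ in general, and at most $C|b-q|/R$ when $|b-q|\le R/3$.
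\end{proof}

The sum of $U$ over the occupied nodes can be as large as $\log N$. To do better, we will show that a node whose $\lambda$ moves steadily in one direction must sit at an unusual place among the marks.

\subsection{Exceptional Marks}

Fix an integer $L\ge 2$. Given a mark $x$ and a length $\sigma$, let $A(\sigma)$ and $B(\sigma)$ count the marks in $[x-\sigma,x]$ and $[x,x+\sigma]$. Set
\[\alpha^-:=\log\frac{B(\sigma)}{A(L\sigma)},\qquad \alpha^+:=\log\frac{B(L\sigma)}{A(\sigma)},\qquad \Delta:=\alpha^+-\alpha^-=\log\frac{A(L\sigma)}{A(\sigma)}+\log\frac{B(L\sigma)}{B(\sigma)}.\]

\begin{definition}
The mark $x$ is \defn{exceptional} at scale $\sigma$ if $\Delta\le\max(1,\alpha^-/2,-\alpha^+/2)$, and \defn{regular} otherwise.
\end{definition}

For a regular mark, the interval $[\alpha^-,\alpha^+]\subseteq[-\log N,\log N]$ is longer than both $1$ and half its distance from $0$. Hence
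\begin{equation}
\label{eq:regular}
\text{at most $C\Lambda$ such intervals can have pairwise disjoint interiors.}
\end{equation}

\begin{lemma}
\label{lem:sparse}
In any interval of length $(L-1)\sigma$, the marks that are exceptional at scale $\sigma$ can be covered by $C\Lambda$ intervals of length $\sigma$.
\end{lemma}

\begin{proof}
It suffices to bound the length of a list $x_1<x_2<\cdots$ of such marks spaced more than $2\sigma$ apart. For $i<j$, we have
\[A_j(\sigma),B_j(\sigma)\le B_i(L\sigma)\qquad\text{and}\qquad A_i(\sigma),B_i(\sigma)\le A_j(L\sigma),\]
so that $\alpha_j^-\le\Delta_i$ and $-\alpha^+_i\le\Delta_j$.

Along the marks with $1<\Delta\le\alpha^-/2$, the number $\alpha^-$ therefore at least halves at each step, so there are at most $C\Lambda$ of them. Symmetrically, at most $C\Lambda$ have $1<\Delta\le-\alpha^+/2$.

Finally, suppose that all marks in the list have $\Delta\le1$. If $x_j$ is neither first nor last, then $\alpha_j^+\ge-1$, and so
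\[B_j(\sigma)\ge e^{-1}B_j(L\sigma)\ge e^{-2}A_j(\sigma)\ge e^{-3}A_j(L\sigma)\ge e^{-3}B_1(\sigma)\ge e^{-4}B_1(L\sigma).\]
Since $\sum_jB_j(\sigma)\le B_1(L\sigma)$, the list has at most $e^4+2$ members.
\end{proof}

Choose once and for all a mark in each occupied node. At a given time, let $E_L=1$ if this mark is exceptional at some scale $\sigma\in2^{\mathbb{Z}}$ with $r\le\sigma\le R/L$, and let $E_L=0$ otherwise.

\subsection{Paying for Rotations}

Fix an occupied node and a sufficiently small absolute constant $\delta_0\le0.17$. For a time interval $J$ in the life of the node, let $\delta(J)$ be the absolute difference between the values of $\lambda$ at the two ends of $J$. We call $J$ \defn{short} if $\delta(J)\le\delta_0$. The next lemma improves one way of paying for $\delta(J)$ into a cheaper one. Its use of monotone counts is reminiscent of J.~Moore's argument for Thompson's group~\cite{Moore}.

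\begin{lemma}
\label{lem:pay}
Let $L\ge\Lambda^2$ be an integer, let $\varepsilon:=1/(1000\log L)$, and let $0\le\varepsilon'\le\varepsilon$ and $0<\gamma\le1$. Suppose that $w\ge0$ is a bounded measurable function of time such that
\[\int_J\big(U\chi^{\varepsilon'}+w\big)\ge\gamma\,\delta(J)^{1+\varepsilon'}\]
for all short $J$. Then, for all short $J$,
\[F(J):=\int_J\big(U\chi^{\varepsilon}+U\chi^{\varepsilon'}E_L+w\big)\ge c\gamma\,\delta(J)^{1+\varepsilon}.\]
\end{lemma}

\begin{proof}
Since $\chi$ is bounded below during the life of the node, Lemma~\ref{lem:rates} shows that the ratio $\delta(J)^{1+\varepsilon}/F(J)$ tends to $0$ with the length of $J$. It therefore attains a maximum $K$ on some short $J$. We must show that $K\le C/\gamma$, so we may assume that $K\ge300\max(1,C_1)$. By symmetry, we may also assume that $\lambda$ increases by $\delta:=\delta(J)$ across $J$. Put
\[\eta:=\delta/L^3\qquad\text{and}\qquad\chi_0:=\delta/L^7,\]
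and note that $L^{7\varepsilon}\le1.01$. Call a time \defn{near} if $\chi>\chi_0$, and \defn{far} otherwise. From $F(J)=\delta^{1+\varepsilon}/K$, we obtain
\begin{equation}
\label{eq:near}
\int_{\rm near}U\le\frac{1.01\,\delta}K,\qquad \int_{\rm near}U\chi^{\varepsilon'}\le\frac{1.01\,\delta^{1+\varepsilon'}}K,\qquad C_1\int_{\rm far}\frac{U\chi}\eta\le\eta.
\end{equation}

We first show that $\lambda$ is almost monotone on $J$. Starting from the beginning of $J$, cut off successive \defn{steps}, each ending as soon as $\lambda$ has changed by $\pm\eta$. Each step contributes at least $\eta^{1+\varepsilon}/K$ to $F(J)$, so there are at most $1.01L^3$ steps. The upward steps outnumber the downward steps by $L^3$, so at most $0.005L^3$ steps go down.

Give each step the weight $(C_1/\eta)\int U$, where the integral is over its near times, and add $1$ if the step goes down. By~\eqref{eq:near}, the total weight is at most $0.01L^3$. Call a step \defn{good} if every block of consecutive steps beginning or ending with it has average weight at most $0.1$. The steps that begin a heavier block can be covered greedily by disjoint heavier blocks, so there are at most $0.1L^3$ of them. The same holds for the steps that end one. Thus at least $0.8L^3$ steps are good.

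Let $x$ be the chosen mark of the node, and at each time let $\sigma$ be the power of two in $[Lr/\delta,2Lr/\delta)$. A point at distance $\sigma$ from $x$ has an offset of size $\asymp L^2\eta$, and a point at distance $L\sigma$ has an offset of size $\asymp L\eta$. We claim that if $s<t$ lie in good steps that are at least $CL^2$ steps apart, then
\begin{equation}
\label{eq:claim}
\alpha^+(t)\le\alpha^-(s).
\end{equation}

To see this, follow the point $q$ that is at $x-L\sigma$ at time $s$. At that time, $\lambda-\theta(q)\ge10\eta$. Consider a time in the $k$th step after the one containing $s$, where $k\ge 0$, and suppose that $\lambda-\theta(q)$ has so far stayed between $\eta$ and $3\delta$. Since $\delta_0$ is small, Lemma~\ref{lem:rates} applies. Let $d$ be the number of downward steps among these $k+1$ steps, and let $d+d'$ be their total weight. Then $\lambda$ has increased by at least $(k+1-2d-3)\eta$. By~\eqref{eq:near}, $\theta(q)$ has changed by at most $(d'+1)\eta$. Since $d+d'\le0.1(k+1)$, the difference $\lambda-\theta(q)$ has increased by at least $(0.8k-4)\eta$, and by at most $2\delta$. So it does stay in the supposed range.

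For $k\ge CL^2$, this forces $q$ to lie within distance $\sigma$ of $x$. Hence $A(\sigma)$ at time $t$ is at least $A(L\sigma)$ at time $s$. Following $x+L\sigma$ backwards from time $t$ shows in the same way that $B(\sigma)$ at time $s$ is at least $B(L\sigma)$ at time $t$. This proves~\eqref{eq:claim}.

By~\eqref{eq:regular} and~\eqref{eq:claim}, at most $C\Lambda L^2\le0.2L^3$ good steps contain a time at which $x$ is regular at scale $\sigma$. At far times we have $r\le\sigma\le R/L$. So there are at least $0.6L^3$ steps in which $E_L=1$ at all far times. Applying the hypothesis to each of them gives
\[0.5\,\gamma\,\delta^{1+\varepsilon'}\le0.6L^3\gamma\,\eta^{1+\varepsilon'}\le F(J)+\int_{\rm near}U\chi^{\varepsilon'}\le\frac{2.01\,\delta^{1+\varepsilon'}}K,\]
so that $K\le5/\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:follow}]
By Lemma~\ref{lem:rates}, the hypothesis of Lemma~\ref{lem:pay} holds with $\varepsilon'=0$, $w=0$, and $\gamma=c$. We apply the lemma twice, first with $L_1:=\lceil\log^3N\rceil$ and then with $L_2:=\lceil\Lambda^3\rceil$. Writing $\varepsilon_1\le\varepsilon_2$ for the two exponents, we conclude that
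\[G:=U\big(\chi^{\varepsilon_2}+\chi^{\varepsilon_1}E_{L_2}+E_{L_1}\big)\]
has integral at least $c$ over the life of any occupied node that triggers a rotation. It remains to show that, at each time, the sum of $G$ over the occupied nodes is at most $C\log\Lambda$.

For $i,k\ge0$, consider the occupied nodes with $2^ky\le R<2^{k+1}y$ and $2^{-i-1}<\chi\le2^{-i}$. They have $U\le2^{-i-k}$ and $r\asymp2^{k-i}y$, and they lie in an interval of length $C2^ky$. Since the tree is balanced, each point lies in at most $C$ of them. So there are at most $C\min(2^i,N)$ of them.

For each scale $\sigma$ in the definition of $E_L$, Lemma~\ref{lem:sparse} covers the relevant exceptional marks by $C\Lambda2^ky/(L\sigma)$ intervals of length $\sigma$, each of which meets at most $C\sigma/(2^{k-i}y)$ of our nodes. There are at most $C(i+1)$ scales, so at most $C2^i(i+1)\Lambda/L$ of our nodes have $E_L=1$. Summing first over $k$, we find that
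\begin{align*}
\sum G&\le C\sum_{i\ge0}\left(2^{-i\varepsilon_2}+2^{-i\varepsilon_1}\frac{(i+1)\Lambda}{L_2}+\min\Big(\frac N{2^i},\frac{(i+1)\Lambda}{L_1}\Big)\right)\\
&\le C\left(\frac1{\varepsilon_2}+\frac\Lambda{\varepsilon_1^2L_2}+\frac{\Lambda\log^2N}{L_1}+1\right)\le C\log\Lambda.\qedhere
\end{align*}
\end{proof}

\section{Volume}
\label{sec:volume}

Let $X^h$ be the sequence $X$ repeated $h$ times. We write $C_X$ for constants that may depend on $n$ and $X$, but on nothing else. In this section, we prove the following.

\begin{theorem}
\label{thm:motion}
For every $h$, the sequence $X^h$ is served by a motion of duration at most $Ch\,\LP(X)+C_X$.
\end{theorem}

The motion will descend the renormalized volume. Descent of this function was used by M.~Bridgeman, J.~Brock, and K.~Bromberg to bound Weil--Petersson distances~\cite{BBB}. We measure speed in a different norm, and we need constants that do not depend on the surface.

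\subsection{Quasi-Fuchsian Orbifolds}

We add the mark $p_{n+2}:=\infty$, and we index the $N$ marks cyclically. A configuration $p$ defines a hyperbolic orbifold, namely the Riemann sphere with a cone point of order $3$ at each mark. We write $\varrho|dz|$ for its metric. By symmetry, the upper half-plane becomes a convex hyperbolic $N$-gon $\Pi$ with all angles $\pi/3$. Using the real line as a marking, we regard configurations up to affine maps as points of the Teichm\"uller space $\mathcal{T}$ of this orbifold.

For $P,P'\in\mathcal{T}$, let $\QF(P,P')=\HH^3/\Gamma$ be the quasi-Fuchsian orbifold with top conformal boundary $P$ and bottom conformal boundary $P'$. The \defn{developing map} is the conformal map from the hyperbolic plane covering $P$ to the top domain of discontinuity. Its Schwarzian derivative descends to a quadratic differential $\varphi$ on $P$, holomorphic apart from at most simple poles at the marks.

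\begin{proposition}
\label{prop:facts}
We will use the following known facts.
\begin{enumerate}
\item $|\varphi|\le\frac32\varrho^2$ \cite{Nehari}.
\item The renormalized volume $V(P,P')$ is a smooth function, invariant under the diagonal action of the mapping class group. Its derivative along a Beltrami differential $\mu$ on $P$ is $\kappa\Re\int\varphi\mu$, for a universal $\kappa>0$ \cite{KS,Schlenker}.
\item $V(P,P')$ differs from the volume of the convex core of $\QF(P,P')$ by at most a constant depending only on $N$ \cite{Schlenker}.
\item The nearest point retraction from each conformal boundary, with its hyperbolic metric, to the facing boundary of the convex core has degree one and is $C$-Lipschitz \cite{EM}.
\end{enumerate}
\end{proposition}

These are usually stated for closed surfaces. We apply them to a fixed finite cover $\Sigma$ of our orbifold by a closed surface, and divide volumes by the degree. We choose $\pi_1(\Sigma)$ to be normal in the group generated by the reflections in the sides of $\Pi$.

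An \defn{interval} $I=(i,\ldots,j)$ of finite marks, containing at least two marks and omitting at least two, is surrounded by a simple closed geodesic. This geodesic is the double of the common perpendicular of the sides $(p_{i-1},p_i)$ and $(p_j,p_{j+1})$ of $\Pi$, and we also denote it by $I$. We call $I$ \defn{pinched} if its length is less than $\ell_0$. Near a very short perpendicular, $\Pi$ looks like an infinite strip. We may therefore fix the absolute constant $\ell_0$ so that a pinched interval has diameter at most $10^{-3}$ times its distance to the other marks. In particular, a pinched curve is the core of an annulus of modulus at least $1$.

We replace each key $k$ of $X^h$ by two successive multicurves,
\[\{(-1,\ldots,k-1),\ (k,\ldots,n+1)\}\qquad\text{and}\qquad\{(0,\ldots,n)\}.\]
This gives a list $D_1,\ldots,D_{2mh}$. If both curves of the first multicurve are pinched, then the configuration serves $k$. The second ensures that each curve of $D_s$ crosses each curve of $D_{s+1}$.

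Fix a configuration $p^0$, and let $\tau_s$ be the product of the Dehn twists about $D_s$. For a multiple $\nu$ of the degree of $\Sigma$ and for $1\le s\le 2mh+1$, set
\[f_s:=\tau_s^\nu\tau_{s+1}^\nu\cdots\tau_{2mh}^\nu\qquad\text{and}\qquad W_s^\nu(P):=\frac1{\kappa\pi}V(P,f_sp^0).\]
By Proposition~\ref{prop:facts}(3), we have $W_s^\nu\ge-C_X$.

\subsection{Two Estimates}

The first estimate is a fractional version of the volume arguments in~\cite{STT,Brock}.

\begin{lemma}
\label{lem:start}
$W_s^\nu(p^0)\le Ch\,\LP(X)+C_X$ for all $s$ and $\nu$.
\end{lemma}

\begin{proof}
Say that a filling of all $N$ marks is \defn{split} along $I=(i,\ldots,j)$ if it is the sum of $Q(i-1,i,j,j+1)$, a filling of $I$, and a filling of the complement of $I$. Take an optimal solution $(\zeta_t)$ of the linear program. For each of the three curves associated to $k_t$, a change of boundedly many triangles turns $\zeta_t$ into a filling split along that curve. So if $I_1,I_2,\ldots$ lists the curves of $D_s,D_{s+1},\ldots$ in order, there are fillings $\xi_l$ split along $I_l$ with
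\[\sum_l\big(1+\|\xi_l-\xi_{l+1}\|\big)\le Ch\,\LP(X).\]

Let $\HH^3/\Gamma=\QF(p^0,f_sp^0)$. Since this quotient is not compact, the volume form of $\HH^3$ has a $\Gamma$-invariant primitive $\beta$. In upper half-space coordinates, it also has the primitive $\beta_0=-dx_1\wedge dx_2/(2x_3^2)$. The form $\beta_0$ has norm $\frac12$, so its integral over a geodesic triangle is at most $\pi/2$. It is invariant under the orientation-preserving isometries fixing $\infty$.

Each lift of a mark to the universal cover of the surface orbifold has a stabilizer of order $3$, which fixes an axis in $\HH^3$. Choose a point on each such axis, equivariantly. Given a mapping class $g$, lift the images under $g$ of the upper and lower half-planes. Each lift labels $N$ of the chosen points by the marks, and so turns a filling $\xi$ into a chain of geodesic triangles. The upper chain minus the lower chain is a cycle modulo $\Gamma$. Let $\beta(g,\xi)$ be the integral of $\beta$ over this cycle. We make three observations.

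\begin{enumerate}
\item We have $|\beta(g,\xi)-\beta(g,\xi')|\le\pi\|\xi-\xi'\|$. Indeed, $\xi-\xi'$ gives two cycles in $\HH^3$, on which we may replace $\beta$ by $\beta_0$.

\item If $\xi$ is split along $I$ and $\tau$ is the twist about $I$, then $|\beta(g\tau^\nu,\xi)-\beta(g,\xi)|\le C$. The twist is supported in the annulus formed by the upper and lower copies of $Q(i-1,i,j,j+1)$, so all other triangles are unchanged modulo $\Gamma$. The two triangulations of this annulus have the same boundary. Their difference therefore lifts to a cycle of eight triangles in the solid torus $\HH^3/\langle g(I)\rangle$. Put a fixed point of $g(I)$ at $\infty$. Since a solid torus has no second cohomology, we may again replace $\beta$ by $\beta_0$.

\item Fix a triangulation $\xi_*$ of the $N$-gon. Then $\beta(1,\xi_*)$ and $\beta(f_s,\xi_*)$ are within $C_X$ of the integrals of $\beta$ over the top and bottom boundaries of the convex core. Indeed, moving the chosen points along their axes sweeps out at most $CN$ geodesic tetrahedra. So, for each boundary, we may assume that these points are the images of the marks under the retraction of Proposition~\ref{prop:facts}(4). In both cases, the retraction is a $C$-Lipschitz map from the fixed orbifold $p^0$, triangulated by the double of $\xi_*$. The geodesic homotopy to its straightening sweeps out volume at most $C_X$.
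\end{enumerate}

We pass from $\beta(1,\xi_*)$ to $\beta(f_s,\xi_*)$ by alternating (1) and (2). By (3) and Stokes' theorem, the convex core has volume at most $Ch\,\LP(X)+C_X$. We conclude by Proposition~\ref{prop:facts}(3).
\end{proof}

The second estimate lets us discard a request once it has been served.

\begin{lemma}
\label{lem:switch}
If the curves of $D_s$ are pinched in $p$, then $|W_{s+1}^\nu(p)-W_s^\nu(p)|\le C$.
\end{lemma}

\begin{proof}
By invariance, $W_s^\nu(p)=W_{s+1}^\nu(\tau_s^{-\nu}p)$. We treat the one or two curves of $D_s$ in turn. Suppose that a curve is the core of a flat cylinder of circumference $1$ and height $M\ge1$. By the Schwarz lemma, the middle half of the cylinder has hyperbolic area at most $C/M$. Lengthening or twisting the cylinder at unit speed is given by a Beltrami differential of size at most $C/M$ on this middle half. By Proposition~\ref{prop:facts}(1) and (2), either deformation changes $W^\nu_{s+1}$ at rate at most $C/M^2$. Now lengthen the cylinder to a height $M'$, twist it $\nu$ times, and shorten it again. The total change is at most $C+C\nu/M'^2$, and $M'$ is arbitrary.
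\end{proof}

\subsection{Drilling the Requests}

We now let $\nu\to\infty$, as in the construction of S.~Kerckhoff and W.~Thurston~\cite{KT}. This restores the mirror symmetry that the twists had broken.

\begin{proposition}
\label{prop:limit}
Along a subsequence of $\nu$, each $W_s^\nu$ converges on configurations to a $C^1$ function $W_s$. For each configuration $p$ and each $s\le2mh$, there is a quadratic differential $\varphi=\varphi(z)\,dz^2$ with $|\varphi|\le\frac32\varrho^2$ such that:
\begin{enumerate}
\item the derivative of $W_s$ along the elementary field with parameters $z,u$ is $-\Re\big(uy^2\varphi(z)\big)$; and
\item each geodesic of $D_s$ has a $\varrho$-unit tangent vector $t$, based in the closed polygon $\Pi$, with $\Re\varphi(t,t)\ge\frac12$.
\end{enumerate}
\end{proposition}

\begin{proof}
Remove from $\Sigma\times[0,1]$ the preimages of $D_s,D_{s+1},\ldots$, placed at successive levels from the top down. The resulting manifold is irreducible. It is also atoroidal: cut along the levels, an incompressible torus falls into annuli lying over a single isotopy class of curves. It cannot pass a level whose curves cross this class, so it surrounds just one removed curve.

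By Thurston's hyperbolization theorem and Ahlfors--Bers theory~\cite{Marden}, this manifold has a unique geometrically finite structure whose only cusps are the removed curves and whose conformal boundary is the lift of $(p,p^0)$. The structure depends continuously on $p$. By uniqueness, it is invariant under the deck group and under complex conjugation. The Schwarzian of its top boundary therefore descends to a differential $\varphi$ with $\varphi(\bar z)=\overline{\varphi(z)}$.

The cover of $\QF(p,f_sp^0)$ is a Dehn filling of this manifold, along slopes that tend to infinity with $\nu$. By the filling theorem for geometrically finite manifolds~\cite{BO,Comar,Bromberg}, such fillings have convex cocompact structures whose holonomies and conformal boundaries converge to those of the unfilled manifold. After quasiconformal deformations with dilatation tending to $1$, the conformal boundaries are constant, so these structures are our quasi-Fuchsian ones. Their Schwarzians are bounded, and a projective structure on a closed Riemann surface is determined by its holonomy. Hence the Schwarzians converge to $\varphi$. Since the numbers $W_s^\nu(p^0)$ are bounded, we obtain the limits $W_s$ by integrating Proposition~\ref{prop:facts}(2).

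Write $\varphi(z)=\sum_i r_i/(z-p_i)$, where the sum is over the finite marks. The residues $r_i$ are real by symmetry. If the marks move along a vector field $v$, then the derivative of $W_s$ is
\[\frac1\pi\Re\int\varphi\,\bar\partial v=-\sum_ir_i\,v(p_i).\]
This gives (1).

For (2), note that a curve of $D_s$ is homotopic from the top boundary into a cusp, so its holonomy is parabolic. Let $H(x)$ be the developing map along a lift of its geodesic, parametrized by arclength, and put the parabolic fixed point at $\infty$. Then $H'$ is periodic. In this coordinate, the Schwarzian of $H$ is $\varphi(t,t)-\frac12$. Writing $\log H'=g_1+ig_2$, we obtain
\[\Re\varphi(t,t)-\tfrac12=g_1''-\tfrac12g_1'^2+\tfrac12g_2'^2,\]
which is nonnegative at a minimum of $g_1$. By symmetry, we may take this point to lie in $\Pi$.
\end{proof}

\subsection{Descent}

Proposition~\ref{prop:limit} gives a definite rate of descent unless its tangent vector lies in a thin part of $\Pi$. To handle that case, we add a term that measures long necks. For four cyclically consecutive marks $a_1,a_2,a_3,a_4$, consider
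\[\log\frac{(a_3-a_1)(a_4-a_2)}{(a_2-a_1)(a_4-a_3)}\qquad\text{and}\qquad-\frac{(a_3-a_2)(a_4-a_1)}{(z-a_1)(z-a_2)(z-a_3)(z-a_4)}\,dz^2 .\]
Both are M\"obius invariant, and the first is positive. Let $\Neck$ and $\psi$ be their sums over all $N$ such quadruples. Differentiating shows that the derivative of $\Neck$ along an elementary field is $\Re\big(uy^2\psi(z)\big)$.

Up to sign, the quantity $y|a-a'|/(|z-a||z-a'|)$ is the sine of the angle that $[a,a']$ subtends at $z$. So each term of $y^2\psi(z)$ is bounded in absolute value by the angle subtended by its middle side $[a_2,a_3]$. These angles sum to $\pi$, so that $y^2|\psi|\le\pi$.

\begin{lemma}
\label{lem:descent}
There are absolute constants $\epsilon,c_0>0$ with the following property. If some curve of $D_s$ is not pinched in $p$, then $W_s+\epsilon\Neck$ has derivative at most $-c_0$ along some elementary field.
\end{lemma}

\begin{proof}
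Since we may choose $u$, it suffices to find $z$ with $y^2|\varphi(z)-\epsilon\psi(z)|\ge c_0$. Let $t$ be the vector given by Proposition~\ref{prop:limit}(2) for an unpinched curve, and let $z_0$ be its base point. We work in the universal cover. By Cauchy's estimate, there is a ball $\mathcal{B}$ about $z_0$ of small absolute radius on which $\Re\varphi(t',t')\ge\frac14$, for all unit vectors $t'$ within a small absolute angle of the parallel transport of $t$.

The angles of $\Pi$ are $\pi/3$, and the lines through nonadjacent sides are disjoint. So, for a small enough absolute radius, $\mathcal{B}$ meets at most two sides. Let $\omega$ be a much smaller absolute constant.

Suppose first that $\Pi\cap\mathcal{B}$ contains a disc of radius $\omega$, with center $z$. The Poincar\'e metric of the interior of $\Pi$ is $|dz|/y$, so the Schwarz lemma gives $y\varrho(z)\ge c\omega$. Hence $y^2|\varphi(z)|\ge c\omega^2$, which suffices once $\epsilon$ is small compared to $\omega^2$.

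Otherwise, $\Pi\cap\mathcal{B}$ is a strip of width at most $C\omega$ between two nonadjacent sides. Our geodesic meets the boundary of $\Pi$ only at right angles. If it did so inside $\mathcal{B}$, it would be the common perpendicular of these two sides, and so it would be pinched. It therefore runs along the strip.

Let $z$ be the point midway across the strip at $z_0$. As $\omega\to0$, the polygon rescaled about $z$ converges to an infinite Euclidean strip. So, after a real M\"obius transformation taking $z$ to $i$, all marks tend to $0$ or $\infty$ and the direction of the strip tends to the vertical. Each of the two groups has at least two marks, because the two sides are not adjacent. The two terms of $\psi$ whose middle sides bound the strip each tend to $-dz^2/z^2$. The sum of the other terms tends to $0$, by the bound in terms of angles. Thus, for small enough $\omega$, we have $\Re\psi(i)\ge1$. Since $\Re\varphi$ is positive on vertical vectors, we also have $\Re\varphi(i)<0$. We conclude that $|\varphi(i)-\epsilon\psi(i)|\ge\epsilon$.
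\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:motion}]
Start at $p^0$. For $s=1,\ldots,2mh$, follow elementary fields along which $W_s+\epsilon\Neck$ decreases at rate at least $c_0/2$, until all curves of $D_s$ are pinched.

We check that each stage ends after finitely many fields. Since $W_s+\epsilon\Neck$ is bounded below, the stage has bounded duration. The logarithm of the ratio of two consecutive gaps between marks changes at rate at most $1$, so the configuration stays in a compact set modulo affine maps. The configurations in this set with an unpinched curve of $D_s$ again form a compact set. On it, the field from Lemma~\ref{lem:descent} can be chosen so that it may be followed for a time bounded away from zero.

The resulting motion serves $X^h$. By Lemma~\ref{lem:start}, the potential starts at a value at most $Ch\,\LP(X)+C_X$. By Lemma~\ref{lem:switch}, it rises by at most $C$ between stages. It never falls below $-C_X$. The duration is therefore at most
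\[\frac2{c_0}\big(Ch\,\LP(X)+Cmh+C_X\big),\]
and $m\le\LP(X)$.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that, for all $n\ge100$ and every sequence $X$ of keys from $\{1,\ldots,n\}$,
\[\tfrac18\,\LP(X)\le\OPT(X)\le C\log\log\log n\cdot\LP(X).\]
In particular, $\OPT(X)$ can be estimated to within a factor $O(\log\log\log n)$ in deterministic time polynomial in $n$ and the length of $X$.
\end{theorem}

\begin{proof}
The first inequality is Lemma~\ref{lem:easy}. A walk serving $X^h$ contains $h$ consecutive walks serving $X$. By Theorems~\ref{thm:follow} and~\ref{thm:motion},
\[h\,\OPT(X)\le\OPT(X^h)\le hm+C\log\Lambda\cdot\big(h\,\LP(X)+C_X\big).\]
Dividing by $h$ and letting $h\to\infty$ gives the second inequality. The last statement follows by solving the linear program.
\end{proof}

\section{Final Remarks}

Theorem~\ref{thm:main} estimates the optimal cost. We have not shown that the walk in its proof can be found in polynomial time, and it would be interesting to round the linear program combinatorially. The walk also depends on future requests, so it does not improve the competitive ratio of online search trees.

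The only unbounded loss occurs in Theorem~\ref{thm:follow}, whose statement involves no three-dimensional geometry. If every motion can be followed with constant overhead, then $\LP(X)$ determines $\OPT(X)$ up to a constant factor. We do not know whether this is so. Finally, one would like to compare $\LP(X)$ with Wilber's second bound~\cite{Wilber} and with the independent rectangle bound~\cite{DHIKP}.

\end{document}
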